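# On Fourier's law for a quantum spin chain between two reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heat conduction in a spin-½ chain between two thermal reservoirs is derived from the Schrödinger dynamics, without noise, disorder or closure assumptions. The chain consists of $M$ XX segments of length $L$, joined by Ising bonds of small, fixed strength. In the limit $L\to\infty$, followed by $M\to\infty$, the chain is in local thermal equilibrium and its energy density solves a nonlinear heat equation with strictly positive conductivity $\kappa$. The steady heat current is $M^{-1}\int_{T_+}^{T_-}\kappa(T)\,dT+o(M^{-1})$, for arbitrary reservoir temperatures $T_\pm$.

## 1 Introduction

A small quantum system weakly coupled to free Fermi reservoirs is by now well understood. Its state converges to a nonequilibrium steady state (NESS) ([JP, FMU]) and obeys linear response ([JOP]). Abou Salem [A-S] showed that it follows the instantaneous NESS when the coupling changes slowly. These results belong to the program, described in [A-SF], of deducing macroscopic laws from quantum statistical mechanics.

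They concern a single junction whose surroundings have prescribed temperatures. In a macroscopic conductor, the temperatures on the two sides of each junction are produced by the dynamics. One expects each junction to pass quasi-statically through a family of steady states, and the temperature profile to obey Fourier's law. Deriving this from a Hamiltonian is the problem posed in [BLR].

Fourier's law has been obtained for dynamics with added noise ([BO]) and under closure assumptions ([BK]). The strategy of first deriving a mesoscopic equation for coupled cells appears in [GG, DL] and, heuristically, for quantum systems in [MMG]. For classical hard spheres, the passage from mechanics through kinetic theory to hydrodynamics is carried out in [DHM]. For interacting fermions, see [MNST] on the kinetic limit, and [T] on macroscopic equilibration in a free chain. I know of no published derivation of Fourier's law for a non-random quantum spin chain with nearest-neighbour interactions.

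We give such a derivation for an XX chain in which every $L$-th bond is an Ising bond. The coupling is small but fixed, and the temperatures are arbitrary. The mean free path $L$ tends to infinity first, as in the Boltzmann–Grad approach. The case of fixed $L$ is not treated.

Several ideas come from elsewhere.

- The scattering theory of one contact is that of [BM, FMU].
- The picture of an interacting defect as a nonlinear boundary condition for free transport appears in [B, DDB].
- That dispersion makes Fermi states quasi-free goes back to [LR]. Our approximation by polynomials is modelled on [BLM].
- The entropy inequality uses the fermionic Ornstein–Uhlenbeck flow, in the spirit of [CM].
- The diffusive limit follows the moment method of [BGL].

Section 2 contains a general entropy inequality (Theorem 2.1), and section 3 introduces the model. In section 4 we state that every contact is in an instantaneous NESS (Theorem 4.1) and that entropy production controls the distance to equilibrium (Theorem 4.2), and we construct the conductivity. The main result, Theorem 5.1, is proven in section 5. The proofs of Theorems 4.1 and 4.2 are in the Appendix.

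## 2 A general entropy inequality

Let $b_q$ be finitely many fermionic annihilation operators. Let $\sigma$ be the product state with $\sigma(b_q^*b_q)=p_q\in(0,1)$. For a family $y=(y_q)$ of operators, set
$$X(y)=\sum_q\big((1-p_q)y_qb_q-p_qb_qy_q\big),\qquad N(y)=\Big\|\sum_q(y_q^*y_q+y_qy_q^*)\Big\|^{1/2}.$$
Then $\sigma(X(y))=0$. We write $S(\omega|\sigma)\ge0$ for the relative entropy.

**Theorem 2.1 (A general entropy inequality).** *For every faithful state $\omega$, and $X=X(y)$,*
$$|\omega(X)|\le\big(N(y)+N([b^*,X])+N([b,X])\big)\,S(\omega|\sigma)^{1/2}.$$

*Proof.* Let $\mathcal G$ be the Lindblad generator with jump operators $\sqrt{1-p_q}\,b_q$ and $\sqrt{p_q}\,b_q^*$. It can be written as
$$\mathcal G A=\tfrac12X([b^*,A])+\tfrac12X([b^*,A^*])^* . \tag{2.1}$$
Hence $\sigma$ is stationary, and $\omega_u=\omega\circ e^{u\mathcal G}$ is faithful.

Let $r_\alpha,|\alpha\rangle$ be the eigenvalues and eigenvectors of the density matrix of $\omega_u$. Put $a=(1-p_q)r_\gamma$ and $a'=p_qr_\alpha$. Direct computation gives
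$$\mathcal I(u):=-\partial_uS(\omega_u|\sigma)=\sum_{q,\alpha,\gamma}|\langle\alpha|b_q|\gamma\rangle|^2(a-a')\log\frac a{a'},$$
$$\omega_u(X(y))=\sum_{q,\alpha,\gamma}\langle\gamma|y_q|\alpha\rangle\langle\alpha|b_q|\gamma\rangle(a-a').$$
Since $(a-a')^2\le(a+a')(a-a')\log(a/a')$, the Schwarz inequality gives $|\omega_u(X(y))|\le N(y)\,\mathcal I(u)^{1/2}$ for every $y$. Now
$$|\omega(X)|\le\int_0^1\big(|\omega_u(X)|+|\omega_u(\mathcal GX)|\big)\,du .$$
The claim follows from (2.1) and $\int_0^1\mathcal I\le S(\omega|\sigma)$. $\Box$

## 3 The Model

**The chain and the reservoirs**

Segments $0,\dots,M$ of spins ½ are arranged on a line. Segments $1,\dots,M-1$ have $L$ sites, and we put $\ell=L+1$. Segments $0$ and $M$ are half-infinite and serve as reservoirs. Segment $i$ has the Hamiltonian
$$H_i=-\tfrac12\sum_x(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}).$$
The adjacent end spins of segments $i$ and $i+1$ interact through $V_i=\frac\lambda4\sigma^3\otimes\sigma^3$. We call this bond *contact $i$*. The total Hamiltonian is $\sum H_i+\sum V_i$, and the heat current through contact $i$ is $\mathcal J_i=\mathrm i[V_i,H_{i+1}]$.

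After a Jordan–Wigner transformation, $H_i$ describes free fermions $c(x)$ with one-particle Hamiltonian $(hu)(x)=-u(x+1)-u(x-1)$ and Dirichlet boundary conditions. Moreover
$$V_i=\lambda(\varphi_1^*\varphi_1-\tfrac12)(\varphi_2^*\varphi_2-\tfrac12),$$
where $\varphi_1,\varphi_2$ are the annihilation operators on the left and right of the contact. The particle number of each segment is conserved.

The initial state $\omega$ is the product of the Gibbs states of the $H_i$, at inverse temperatures $\beta_0=\beta_-$, $\beta_M=\beta_+$, and $\beta_i=\beta^0(i/M)$ otherwise. Here $\beta_\pm\in\mathbf R$ and $\beta^0\in C[0,1]$ are arbitrary. Expectations at time $t$ are written $\langle\cdot\rangle_t$.

Let $I=(-2,2)$ and $\varepsilon=-2\cos k$, with $k\in(0,\pi)$. Define
$$d(\varepsilon)=k'(\varepsilon)=(4-\varepsilon^2)^{-1/2}\ge\tfrac12,\qquad \rho(\varepsilon)=\frac{\sin k}\pi,\qquad f_\beta(\varepsilon)=\frac1{1+e^{\beta\varepsilon}} .$$
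The equilibrium energy per site is $e(\beta)=\pi^{-1}\int_I\varepsilon f_\beta\,d(\varepsilon)\,d\varepsilon$. For functions on $I$, $\|\cdot\|$ is the norm of $L^2(\rho\,d\varepsilon)$. It dominates the norm of $L^1(d\varepsilon)$.

On the half-line,
$$K(t):=\langle\delta_1,e^{-\mathrm ith}\delta_1\rangle=\int_I\rho\, e^{-\mathrm i\varepsilon t}d\varepsilon=O(|t|^{-3/2})$$
is integrable. Put $D=\mathrm i\partial_t$. Convolution with $K$ is $2\pi\rho(D)$. Convolution with $-\mathrm iK1_{t>0}$ is $G(D)$, where $G=-e^{\mathrm ik}$ on $I$ and $G$ is real off $I$.

**A single contact**

Consider two half-infinite chains, with freely evolving end fields $\psi_1(t),\psi_2(t)$. They satisfy $\{\psi_j(t),\psi_j(t')^*\}=K(t-t')$. The interacting fields $\varphi_j$ and outgoing fields $b_j$ are defined by
$$\varphi_j=\psi_j+G(D)F_j,\qquad b_j=\psi_j-2\pi\mathrm i\rho(D)F_j,\qquad F_1=\lambda(\varphi_2^*\varphi_2-\tfrac12)\varphi_1, \tag{3.1}$$
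with $F_2$ defined symmetrically.

Let $\mathcal W$ be the Banach algebra of formal series $\sum\int\psi^\#_{j_1}(t_1)\cdots\psi^\#_{j_m}(t_m)\,d\nu$. The coefficients $\nu$ are finite measures, and the norm is $\sum2^m\|\nu\|$. For $|\lambda|\le\lambda_0$, a small absolute constant, the first equation in (3.1) is a contraction on the ball of radius 3. Thus $\varphi,F,b\in\mathcal W$, and
$$\|F_1\|_{\mathcal W}\le C|\lambda|,\qquad\|F_1-\lambda(\psi_2^*\psi_2-\tfrac12)\psi_1\|_{\mathcal W}\le C\lambda^2 . \tag{3.2}$$
The same contraction works in operator norm. So any operator solution with $\|\psi(t)\|\le2$ and $\|\varphi(t)\|\le3$ is given by these series.

If the contact is switched on only during $[-\tau,\tau]$, Duhamel's formula gives (3.1) with $F$ cut off to that interval. In that case $b=U^*\psi U$ for a unitary $U$. The series converge in norm as $\tau\to\infty$, so $b$ obeys the same anticommutation relations as $\psi$. Furthermore $\varphi(t)=b(t)+\mathrm i\int_t^\infty K(t-t')F(t')dt'$. The same contraction therefore expresses $\varphi$ and $\psi$ as series in $b$, with bounded $\mathcal W$-norm.

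For a pair $n=(n_1,n_2)$ of measurable functions $I\to[0,1]$, let $\omega_n$ be the gauge invariant quasi-free product state with
$$\omega_n(\psi_j(0)^*\psi_j(t))=\int\rho\, n_je^{-\mathrm i\varepsilon t}d\varepsilon .$$
The correlation functions of the $\varphi_j$ in $\omega_n$ are those of the NESS with incoming distributions $n$. For $n_1=n_2=f_\beta$ this is the $\beta$-KMS state of the two coupled chains, since $\varphi$ and $\psi$ generate the same algebra.

The *scattering map* $T$ is defined by
$$\omega_n(b_j(0)^*b_j(t))=\int\rho\,(Tn)_je^{-\mathrm i\varepsilon t}d\varepsilon .$$
The anticommutation relations give $0\le Tn\le1$. With $\eta(p)=-p\log p-(1-p)\log(1-p)$, put
$$Q=Tn-n,\qquad J(n)=\int\varepsilon\, Q_2\,d\varepsilon,\qquad\mathcal D(n)=\sum_j\int\big(\eta((Tn)_j)-\eta(n_j)\big)d\varepsilon .$$
The map $T$ commutes with the exchange $1\leftrightarrow2$. By spin-flip symmetry it also commutes with $n(\varepsilon)\mapsto1-n(-\varepsilon)$. Pairs fixed by the latter map are called *symmetric*.

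Let $\mathcal A$ be the separable Banach algebra of real functions on $I$ that are restrictions of Fourier transforms of $L^1$ functions. It contains $\rho$ and $\varepsilon$. Let $W_j$ be the spectral measure of $t\mapsto\omega_n(\varphi_j(0)^*F_j(t))$.

On $I$ we have $\psi=\varphi+e^{\mathrm ik(D)}F$ and $b=\varphi+e^{-\mathrm ik(D)}F$. Hence $Q_j\,d\varepsilon=4\pi\operatorname{Im}W_j$ there. Off $I$, $\operatorname{Im}W_j=0$, because $\psi$ has no spectral weight there and $G$ is real. Therefore
$$\int\chi\, Q_j\,d\varepsilon=4\pi\operatorname{Im}\omega_n\big(\varphi_j(0)^*(\chi(D)F_j)(0)\big),\qquad\chi\in\mathcal A. \tag{3.3}$$

## 4 The scattering map and NESS

A particle of energy $\varepsilon$ crosses a segment in time $\ell d(\varepsilon)$. This suggests the following equations for the distributions $n^i(s)=n^i(\cdot,s)$ arriving at contact $i$ at time $t=s\ell$. For $s>0$,
$$n_1^{i+1}(\varepsilon,s+d(\varepsilon))=(Tn^i(s))_2(\varepsilon),\qquad n_2^{i-1}(\varepsilon,s+d(\varepsilon))=(Tn^i(s))_1(\varepsilon). \tag{4.1}$$
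The initial data are $n^i=(f_{\beta_i},f_{\beta_{i+1}})$ for $s<d(\varepsilon)$. The reservoirs impose $n^0_1\equiv f_{\beta_-}$ and $n_2^{M-1}\equiv f_{\beta_+}$.

By (3.3), $T$ is weak-$*$ continuous. Since $d\ge\frac12$, (4.1) has a unique solution, constructed in time steps of length $\frac12$, and this solution is symmetric. Put
$$E_i(s)=\int_I d\varepsilon\,\varepsilon\int_s^{s+d(\varepsilon)}(n_1^i+n_2^{i-1})(\varepsilon,s')\,ds' .$$

**Theorem 4.1 (Instantaneous NESS).** *Fix $|\lambda|\le\lambda_0$, $M$ and $S<\infty$. Let $O$ be a polynomial in the $\varphi_j^\#(u)$, and let $O^i$ be the corresponding observable at contact $i$. As $L\to\infty$,*
$$\langle O^i\rangle_{s\ell}\to\omega_{n^i(s)}(O),\qquad\langle\mathcal J_i\rangle_{s\ell}\to\frac{J(n^i(s))}{2\pi},\qquad\frac{\langle H_i\rangle_{s\ell}}L\to\frac{E_i(s)}{2\pi}$$
*in $L^1([0,S],ds)$, the last for $1\le i\le M-1$.*

For symmetric $n$, let $\mu(n)=\frac12\int\rho\,\varepsilon\,(n_1+n_2)d\varepsilon$. This ranges over an interval $[-\mu_*,\mu_*]$. The map $\beta\mapsto\mu(f_\beta,f_\beta)$ is a decreasing homeomorphism from $[-\infty,\infty]$ onto that interval. We write $f^\mu$ for the Fermi function with parameter $\mu$, and put $\delta(n)=n-f^{\mu(n)}$.

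**Theorem 4.2 (Entropy production).** *Let $0<|\lambda|\le\lambda_0$.*

*(i) For all $n$, $\int\varepsilon(Q_1+Q_2)d\varepsilon=0$ and $\|Q\|^2\le C\mathcal D(n)$. The pairs $(f_\beta,f_\beta)$ are fixed by $T$.*

*(ii) Uniformly in symmetric $n$, $\|\delta(n)\|\to0$ as $\mathcal D(n)\to0$.*

*(iii) For each compact $\mathcal K\subset(-\mu_*,\mu_*)$, we have $\|\delta(n)\|^2\le C_{\mathcal K}\mathcal D(n)$ for all symmetric $n$ with $\mu(n)\in\mathcal K$.*

We now linearize $T$. The $\omega_n$-expectation of a monomial of degree $m$ is a Pfaffian. Its $r$-th derivative in $n$ is a sum of at most $m^{2r}$ terms. Each term is a product of $r$ factors $\pm\int\rho\,\dot n_je^{-\mathrm i\varepsilon t}d\varepsilon$ and the expectation of a shorter monomial, which has modulus at most 1.

Combining this with (3.2), (3.3) and the exchange symmetry, we obtain, for odd $\chi\in\mathcal A$ and symmetric $n$,
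$$\int\chi\,(Q_2-Q_1)\,d\varepsilon=-\int(\mathcal L_\beta\chi)(n_2-n_1)\,d\varepsilon+O\big(\|\chi\|_{\mathcal A}\|n-f_\beta\|^2\big). \tag{4.2}$$
Here $\mathcal L_\beta$ is an operator on the odd functions in $\mathcal A$. It is smooth in $\beta$ and has norm at most $C|\lambda|\le1$. With $\langle u,v\rangle_\beta=\int uv\,f_\beta(1-f_\beta)d\varepsilon$, define
$$\Lambda(\beta)=\frac1{2\pi}\big\langle\varepsilon,(2-\mathcal L_\beta)^{-1}\mathcal L_\beta\,\varepsilon\big\rangle_\beta . \tag{4.3}$$

**Lemma 4.3.** *For $0<|\lambda|\le\lambda_0$, $\Lambda$ is smooth and strictly positive on $\mathbf R$.*

*Proof.* Let $\mathcal C=1-\mathcal L_\beta$ and $u=(1+\mathcal C)^{-1}\varepsilon$. Then $2\pi\Lambda=\|u\|_\beta^2-\|\mathcal Cu\|_\beta^2$. If $\mathcal Cu=0$ we are done.

Otherwise put $f=f_\beta$, $g=f(1-f)\mathcal Cu$ and $n=(f-tg,f+tg)$, with $t$ small. Let $S(n|f)$ be the binary relative entropy, integrated over $I$ and summed over $j$. Energy conservation and Theorem 4.2 (iii) give
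$$S(Tn|f)=S(n|f)-\mathcal D(n)\le t^2\|\mathcal Cu\|_\beta^2-ct^2\|g\|^2+O(t^3).$$
Pointwise, the binary relative entropy of $p$ with respect to $f$ is at least $a(p-f)-\frac12a^2f(1-f)-C|a|^3$. Taking $a=(-tu,tu)$ and using (4.2), we get
$$S(Tn|f)\ge2t^2\|\mathcal Cu\|_\beta^2-t^2\|u\|_\beta^2-O(t^3).$$
Hence $2\pi\Lambda\ge c\|g\|^2>0$. $\Box$

## 5 Fourier's law and the heat equation

Let $\Psi'=\Lambda$. We consider the problem
$$\partial_re(\beta)+\partial_x\big(\Lambda(\beta)\partial_x\beta\big)=0,\qquad\beta(0,\cdot)=\beta^0,\qquad\beta(r,0)=\beta_-,\quad\beta(r,1)=\beta_+ . \tag{5.1}$$
A *solution* is a bounded weak solution with $\Psi(\beta)\in L^2_{loc}(dr;H^1(0,1))$. In terms of the temperature $T=1/\beta$, (5.1) reads $\partial_re=\partial_x(\kappa\,\partial_xT)$, with $\kappa=\beta^2\Lambda$. Let $\beta_*$ be the stationary solution, for which $\Psi(\beta_*)$ is affine in $x$.

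**Theorem 5.1 (Fourier's law).** *Let $0<|\lambda|\le\lambda_0$. Then (5.1) has a unique solution $\beta$, and the following holds.*

*(i) Heat equation. Put $t=rM^2\ell$. For every $r_0<\infty$ and $\phi\in C([0,r_0]\times[0,1])$,*
$$\lim_{M\to\infty}\lim_{L\to\infty}\frac1M\sum_{i=1}^{M-1}\int_0^{r_0}\Big|\frac{\langle H_i\rangle_t}L-e\big(\beta(r,\tfrac iM)\big)\Big|\,dr=0,$$
$$\lim_{M\to\infty}\lim_{L\to\infty}\sum_i\int_0^{r_0}\phi(r,\tfrac iM)\,\langle\mathcal J_i\rangle_t\,dr=\int_0^{r_0}\!\!\int_0^1\phi\,\Lambda(\beta)\,\partial_x\beta\,dx\,dr .$$

*(ii) Local equilibrium. In the same mean sense as the energy, $\langle O^i\rangle_t$ converges to the expectation of $O$ in the KMS state at inverse temperature $\beta(r,i/M)$.*

*(iii) Steady state. Let $J_M$ be any limit point, as $S\to\infty$, of*
$$\lim_{L\to\infty}\frac1{S\ell}\int_0^{S\ell}\langle\mathcal J_i\rangle_t\,dt .$$
*The set of limit points does not depend on $i$, and*
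$$\lim_{M\to\infty}MJ_M=\int_{\beta_-}^{\beta_+}\Lambda(\beta)\,d\beta .$$
*In the same order of limits, the time average of $M^{-1}\sum_i|\langle H_i\rangle_t/L-e(\beta_*(i/M))|$ tends to zero.*

For positive temperatures, the integral in (iii) equals $\int_{T_+}^{T_-}\kappa(T)\,dT$.

By Theorem 4.1, it suffices to study (4.1). We first show that small entropy production forces the temperature to be nearly constant locally.

A *cell* $z=(i,m)$ is contact $i$ during the time interval $[m,m+1]$, and $\int_z$ denotes the time integral over it. Put $\mu_z=\int_z\mu(n)$. Let $\mathcal D_z$ be the sum of $\int_{z'}\mathcal D(n)$ over all cells within a fixed, sufficiently large distance $R$ of $z$. Only cells with $m\ge R$ are considered.

**Lemma 5.2.** *Let $Y_z=\sum_{|z'-z|\le1}\int_{z'}\|n-f^{\mu_z}\|^2$. Then $Y_z\to0$ as $\mathcal D_z\to0$, uniformly. If $\mu_z$ lies in a compact set $\mathcal K\subset(-\mu_*,\mu_*)$, then $Y_z\le C_{\mathcal K}\mathcal D_z$.*

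*Proof.* Let $I_0\subset(0,2)$ be the interval on which $1\le d\le2$. Write $\mu^i(s)=\mu(n^i(s))$. For $\varepsilon\in I_0$ and $s'=s+d(\varepsilon)$, (4.1) gives
$$f^{\mu^{i+1}(s')}(\varepsilon)-f^{\mu^i(s)}(\varepsilon)=\delta^i_2(\varepsilon,s)+Q_2^i(\varepsilon,s)-\delta_1^{i+1}(\varepsilon,s'). \tag{5.2}$$
There is a mirror identity for the contacts $i$ and $i-1$.

Call $(i,s)$ and $(i\pm1,s')$ *linked* if $1\le s'-s\le2$. Divide time into intervals of length $\frac14$. Two intervals at adjacent contacts, offset by $\frac54$ or $\frac32$, are completely linked, and these links make the intervals a connected graph. This yields a Poincaré inequality. The variance of a function on a box is bounded by a constant times the integral of its squared differences over linked pairs in a larger box.

As $\mathcal D_z\to0$, the right side of (5.2) tends to zero in $L^2(d\varepsilon\,ds)$, by Theorem 4.2 (i), (ii). The map $\mu\mapsto f^\mu(\varepsilon)$ is continuous and strictly monotone on $[-\mu_*,\mu_*]$, uniformly for $\varepsilon\in I_0$. So $\mu^i(s)-\mu_z\to0$ in mean square on a box around $z$. This proves the first claim.

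For the second claim we may assume that $\mathcal D_z$ is small. Choose compact intervals $\mathcal K\Subset\mathcal K_1\Subset\mathcal K_2\subset(-\mu_*,\mu_*)$. Call $(i,s)$ *bad* if $\mu^i(s)\notin\mathcal K_2$. There is $c_1>0$ such that $|f^\mu-f^{\mu'}|\ge2c_1$ on $I_0$ whenever $\mu\notin\mathcal K_2$ and $\mu'\in\mathcal K_1$.

Bad times with $\mathcal D(n^i(s))\ge c_2$ have measure at most $\mathcal D_z/c_2$. At any other bad time, if $c_2$ is small, $|\delta_2^i+Q_2^i|\le c_1$ on three quarters of $I_0$. By the first part, also $\mu^{i+1}(s+d(\varepsilon))\in\mathcal K_1$ on three quarters of $I_0$. On the intersection of these sets, (5.2) gives $|\delta_1^{i+1}(\varepsilon,s+d(\varepsilon))|\ge c_1$. (At the last contact, use the mirror identity.) Integrating over $\varepsilon$ and $s$, and applying Theorem 4.2 (iii), we find that the bad times have measure $O(\mathcal D_z)$.

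For linked pairs that are not bad, the difference of the two values of $\mu$ is bounded by a constant times the right side of (5.2). Its square integrates to $O(\mathcal D_z)$. The Poincaré inequality and Theorem 4.2 (iii) finish the proof. $\Box$

*Proof of Theorem 5.1.*

*Step 1: the dissipation bound.* Write $J^i=J(n^i)$ and $\mathcal D^i=\mathcal D(n^i)$. By (4.1) and energy conservation,
$$\dot E_i=J^{i-1}-J^i. \tag{5.3}$$
Define $S_i$ like $E_i$, with $\eta(n)$ in place of $\varepsilon n$. Let $\bar\beta_i$ interpolate linearly between $\bar\beta_0=\beta_-$ and $\bar\beta_M=\beta_+$. The function $\mathcal F=\sum_{i=1}^{M-1}(\bar\beta_iE_i-S_i)$ is $O(M)$.

By concavity of $\eta$, the net entropy fluxes into the two reservoirs are at most $-\beta_-J^0$ and $\beta_+J^{M-1}$. Since $|J^i|\le C(\mathcal D^i)^{1/2}$,
$$\dot{\mathcal F}\le-\sum_i\mathcal D^i+\frac{\beta_+-\beta_-}M\sum_iJ^i\le-\frac12\sum_i\mathcal D^i+\frac CM .$$
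Hence, on every time interval of length $r_0M^2$,
$$\int\sum_i\mathcal D^i\,ds\le C(1+r_0)M. \tag{5.4}$$

*Step 2: compactness.* Let $s_M$ be either $0$ or a sequence of integers with $s_M/M^2\to\infty$. Regard all quantities as functions of $r=(s-s_M)/M^2$ and $x=i/M$. All limits below are taken along subsequences, locally in $r$.

By (5.4), $M\mathcal D_z^{1/2}$ and $MJ$ are bounded in $L^2(dr\,dx)$. Let $2\pi j$ be a weak limit of $MJ$.

Let $\theta$ be a smooth function that is constant near $\pm\mu_*$. For neighbouring cells, Lemma 5.2 gives
$$|\theta(\mu_z)-\theta(\mu_{z'})|\le C\mathcal D_z^{1/2}. \tag{5.5}$$
So the discrete $x$-gradient of $\theta(\mu_z)$ is bounded in $L^2$.

Regard $e$ as a continuous, strictly increasing function of $\mu$. Lemma 5.2 and the integrability of $d(\varepsilon)$ imply that $E_i-2\pi e(\mu_z)\to0$ in measure. By (5.3), spatial mollifications of $E$ are equicontinuous in $r$. By (5.5), $\theta(\mu_z)$ is close in $L^2$ to its spatial mollifications, uniformly in $M$. Thus the weak limit of $e(\mu_z)\theta(\mu_z)$ is the product of the weak limits.

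The Young measure of $\mu_z$ therefore gives $e$ and every nondecreasing $\theta$ zero covariance. So it is a Dirac measure, and $\mu_z\to\mu(r,x)$ almost everywhere along a subsequence. Moreover $\theta(\mu)\in L^2(dr;H^1)$, and
$$\partial_re(\mu)+\partial_xj=0. \tag{5.6}$$

At contact $0$ we have $n_1=f_{\beta_-}$, and the time average of $\mathcal D^0$ tends to zero by (5.4). Theorem 4.2 (ii) then shows that $\theta(\mu)$ has the boundary value corresponding to $\beta_-$. The same holds at $x=1$ with $\beta_+$.

*Step 3: the current.* For odd $\chi\in\mathcal A$, put
$$A_i(s)=\int d\varepsilon\,\chi\int_s^{s+d(\varepsilon)}(n_1^i-n_2^{i-1})\,ds'.$$
By (4.1),
$$\dot A_i=\int\chi\,\big[2(n_2^{i-1}-n_1^i)+Q_2^{i-1}-Q_1^i\big]\,d\varepsilon. \tag{5.7}$$
Integrate (5.7) over the cell $z$, multiply by $M\phi(r,x)g(\mu_z)$, and average over cells. Here $\phi$ and $g$ are smooth and compactly supported in the interior of their domains.

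By (5.5), neighbouring values of $\phi g$ differ by $O(M^{-1}+\mathcal D_z^{1/2})$. Summation by parts and the Schwarz inequality then show the following. A difference, in $i$ or in $m$, of a bounded quantity that tends to zero in measure contributes $o(1)$. This applies to $A_i$, to $\int_z\int\chi Q_2$, and to $\int_z\int\chi(n_2-f^{\mu_z})$.

Put $\Phi_\chi(\mu)=\int\chi f^\mu d\varepsilon$ and $z'=(i-1,m)$. We are left with
$$M\,g(\mu_z)\Big\{\int_z\!\int\chi\,[2(n_2-n_1)+Q_2-Q_1]\,d\varepsilon-2\big(\Phi_\chi(\mu_z)-\Phi_\chi(\mu_{z'})\big)\Big\}\to0$$
in the sense of distributions.

By Lemma 5.2, $Mg(\mu_z)\int_z(n_2-n_1)$ is bounded in $L^2(dr\,dx;L^2(\rho\,d\varepsilon))$. Let $\xi$ be a weak limit. Apply (4.2) at the equilibrium $f^{\mu_z}$. The error is $O(M\mathcal D_z)$, whose average tends to zero. Let $\beta(r,x)$ be the inverse temperature corresponding to $\mu(r,x)$. Since $\mu_z$ converges almost everywhere, we obtain
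$$\int\big((2-\mathcal L_\beta)\chi\big)\,\xi\,d\varepsilon=-2g(\mu)\,\langle\varepsilon,\chi\rangle_\beta\,\partial_x\beta .$$
Applying (4.2) to $J=\frac12\int\varepsilon(Q_2-Q_1)d\varepsilon$ gives, in the same way,
$$2\pi g(\mu)\,j=-\frac12\int(\mathcal L_\beta\varepsilon)\,\xi\,d\varepsilon .$$
Since $\mathcal A$ is separable, the first identity holds for all $\chi$ at almost every $(r,x)$. Choose $\chi=(2-\mathcal L_\beta)^{-1}\mathcal L_\beta\varepsilon$ there. By (4.3),
$$j=\Lambda(\beta)\,\partial_x\beta\qquad\text{almost everywhere on }\{|\beta|<\infty\}. \tag{5.8}$$

*Step 4: identification of the limit.* We first show that $\beta$ is bounded. Let $[e_1,e_2]$ be a compact interval inside the open range of $e$, containing the initial and boundary energies. Let $\Gamma$ be a smooth convex function that vanishes exactly on $[e_1,e_2]$, with $\Gamma''$ compactly supported in the open range. Then $\Gamma'(e)\in L^2(dr;H_0^1)$.

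By convexity,
$$\Gamma(e(r))-\Gamma(e(r-h))\le\Gamma'(e(r))\,\big(e(r)-e(r-h)\big).$$
Insert (5.6), divide by $h$ and let $h\to0$, as in [AL]. For $y(r)=\int\Gamma(e)\,dx$, (5.8), Lemma 4.3 and Poincaré's inequality give, in the sense of distributions,
$$\dot y\le\int j\,\partial_x\Gamma'(e)\,dx\le-c\int(\partial_x\Gamma'(e))^2dx\le-c'y^2 .$$
If $s_M=0$, we apply this with $e$ extended to $r<0$ by its initial value and $j$ by zero, and conclude that $y\equiv0$. If $s_M/M^2\to\infty$, then $y$ is bounded and defined on all of $\mathbf R$, so again $y\equiv0$. Thus $\beta$ is bounded and solves the equation and the boundary conditions in (5.1).

For two such solutions, $w=e(\beta)-e(\beta')$ satisfies
$$\partial_r\|w\|_{H^{-1}}^2=2\int w\,\big(\Psi(\beta)-\Psi(\beta')\big)\,dx\le-c\|w\|^2_{H^{-1}} .$$
For $s_M=0$ this gives uniqueness, so the whole sequence converges. This proves (i). Claim (ii) follows from Lemma 5.2 and the continuity of $n\mapsto\omega_n(O)$.

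For $s_M/M^2\to\infty$, the same inequality on all of $\mathbf R$ forces $\beta=\beta_*$. Since $s_M$ was arbitrary, the convergence is uniform over all time windows of length $M^2$ that start after $s=M^3$. On each such window, the mean of $MJ/2\pi$ over time and over contacts tends to $\Psi(\beta_+)-\Psi(\beta_-)$, and the energy profile tends to $e(\beta_*)$. By (5.3) and the boundedness of $E_i$, long-time averages of $J^i$ do not depend on $i$. This proves (iii). $\Box$

*Remarks.*

(1) *Order of limits.* By a diagonal argument, (i) and (ii) hold in a joint limit with $L\ge L(M)$. The proof gives no bound on $L(M)$. Fourier's law at fixed $L$, at large $\lambda$, or at nonzero magnetization is not proven here.

(2) *Quasi-static evolution.* In [A-S], the instantaneous NESS changes because an external agent varies the coupling. Here the Hamiltonian is constant. Each contact is driven slowly by the heat that has passed through the others, and (5.1) is the resulting law of motion.

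## 6 Appendix

**Proof of Theorem 4.1**

We may fix the parity of $\ell$. Throughout, $f\in C_c^\infty(I)$, and $o(1)$ refers to $L\to\infty$.

*Exact identities.* Let the dynamics be free for $t<0$. At each end of a segment, let $\varphi(t)$ be the Heisenberg field. Let $F$ be as in (3.1) for $t>0$, and zero for $t<0$. Define $\psi$ and $b$ by (3.1). Then $\|\psi\|\le2$, the fields $\varphi,\psi,b$ are uniformly equicontinuous in $t$, and $F$ is the series of section 3 evaluated on $1_{t>0}\psi$. In a reservoir, $\psi$ is the free field.

Apply Duhamel's formula from time $t-t_0$, with $t_0>2|u|$. Let $\delta$ be the unit vector at the end site. Then $\psi(t+u)$ differs in norm from $c(e^{\mathrm i(t_0+u)h}\delta)$, evolved to time $t-t_0$, by at most $|\lambda|\int_{t_0/2}^\infty|K|+o(1)$. Hence $\{\psi(t+u),\psi(t)^*\}\to K(u)$ in norm, uniformly in $t$. Since $\|X\|^2\le\|\{X,X^*\}\|$, it follows that
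$$\limsup_L\sup_t\|\psi(t)-f(D)\psi(t)\|^2\le\int\rho\,|1-f|^2d\varepsilon. \tag{A.1}$$

In a finite segment with ends $l$ and $r$,
$$Dc(x)=-c(x+1)-c(x-1)+\delta_{x,1}F_l+\delta_{x,L}F_r .$$
Apply $f(D)$, put $\zeta=e^{\mathrm ik(D)}$, and solve this recursion from either end. This gives
$$(\zeta-\zeta^{-1})f(D)c(x)=f(D)(\zeta^xb_l-\zeta^{-x}\psi_l)=f(D)(\zeta^{\ell-x}b_r-\zeta^{x-\ell}\psi_r).$$
Comparing two consecutive values of $x$, we get
$$f(D)\psi_r=-f(D)e^{\mathrm i\ell k(D)}b_l,\qquad f(D)\psi_l=-f(D)e^{\mathrm i\ell k(D)}b_r. \tag{A.2}$$

*Polynomial fields.* We define the following recursively.

- A *free atom* is $f(D)$ applied to a freely evolving end field or to its adjoint.
- A *polynomial field* is a finite sum of terms $\chi(t/\ell)Z_1(t)\cdots Z_m(t)$, with $\chi$ smooth and the $Z_a$ atoms.
- A *returned atom* is $f(D)e^{\mathrm i\ell k(D)}P$. Here $P$ is a polynomial field whose terms have odd $m$ and compactly supported $\chi$.

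Atoms are odd. The class of atoms is stable under fixed time shifts. It is stable under adjoints, because $k(-\varepsilon)=\pi-k(\varepsilon)$. It is also stable under conjugation by $\Delta^{1/2}$, where $\Delta$ is the modular operator of $\omega$, since this only multiplies $f$ by $e^{\pm\beta_i\varepsilon/2}$ in the free atoms.

**Lemma A.1.** *Let $Z_1,\dots,Z_m$ be atoms. Uniformly for $|t|\le S\ell$, $\omega(Z_1(t)\cdots Z_m(t))$ is bounded. It differs by $o(1)$ from the value that Wick's rule assigns to it from the two-point functions. Up to $o(1)$, the two-point functions are Lipschitz in $t/\ell$, uniformly in $L$.*

*Proof.* Expand the atoms down to free atoms and apply Wick's theorem. Each term is described by a graph. It has a root at time $t$, and a vertex $v$ for each time integration, with weight $\chi_v(t_v/\ell)$. A *tree edge* joins each vertex to its parent. The other edges are contractions of free atoms.

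Each edge $e$ carries a kernel
$$\int f_e(\varepsilon)\,e^{\mathrm i\ell\theta_ek(\varepsilon)-\mathrm i\varepsilon(t_{e^+}-t_{e^-})}\,d\varepsilon,\qquad f_e\in C_c^\infty(I),\quad\theta_e\in\mathbf Z .$$
On a tree edge, $\theta_e=1$ and $e^+$ is the parent. For a contraction in a finite segment, this form results from Poisson summation over the momenta $\pi q/\ell$. All times are $O(\ell)$, so by nonstationary phase the terms with large $|\theta_e|$ sum to $O(\ell^{-\infty})$. For a contraction in a reservoir, $\theta_e=0$.

Group the $Z_a$ into blocks connected by contractions. The amplitude factorizes over blocks, and each block contains an even number of atoms. The terms in which all blocks are pairs sum to Wick's rule. So consider a single block.

Let $\partial$ send a vector $(\varepsilon_e)$ to its divergence at the non-root vertices. Let $\mathcal Z=\ker\partial$ be the space of closed flows, and let $\mathcal R$ be the right inverse of $\partial$ supported on the tree. Integrate over the $t_v$, and substitute $\varepsilon=z+\mathcal Rp/\ell$ with $z\in\mathcal Z$. Up to a constant, the amplitude becomes
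$$\int dp\,\prod_v\hat\chi_v(p_v)\,e^{\mathrm ip_vt/\ell}\int_{\mathcal Z}dz\,\Big(e^{\mathrm i\ell\Theta}\prod_ef_e\Big)(z+\mathcal Rp/\ell),\qquad\Theta(\varepsilon)=\sum_e\theta_ek(\varepsilon_e).$$
This is bounded and Lipschitz in $t/\ell$.

The function $\Theta$ is analytic on the convex set $\{z\in\mathcal Z:\ z_e\in I\text{ for all }e\}$. If it is not constant there, its critical set is null. The amplitude then tends to zero, by the Riemann–Lebesgue lemma and dominated convergence in $p$. It remains to show that $\Theta$ is not constant when the block has more than two atoms.

Suppose that it is constant. Then $(\theta_ed(z_e))_e$ is orthogonal to $\mathcal Z$. So there are numbers $s_v(z)$, with $s_{\rm root}=0$, such that
$$s_{e^+}-s_{e^-}=\theta_e\,d(z_e)\quad\text{for all }e.$$
Following the tree, we see that $s_v<0$ at every non-root vertex.

The root has at least three edges, and the graph stays connected when the root is removed. Take three root edges, and the median $v$ of their endpoints in a spanning tree of the remaining graph. This gives three edge-disjoint paths $P_1,P_2,P_3$ from the root to $v$.

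Call two edges equivalent if their coordinates agree up to sign on $\mathcal Z$. The unit flow out along $P_1$ and back along $P_2$ is nonzero on these two paths and vanishes on $P_3$. By this and the two analogous flows, no equivalence class meets two of the paths, and the coordinates of the path edges are nonzero functionals on $\mathcal Z$.

The functions $d(z_e)$ belonging to distinct such classes are linearly independent, because on a generic line through $0$ they have distinct singularities. Now $s_v$ is a linear combination of the functions belonging to $P_1$, and also of those belonging to $P_2$. Hence $s_v\equiv0$, a contradiction. $\Box$

Let $\Omega$ be the GNS vector of $\omega$. A field is *bounded* if its operator norm is bounded uniformly in $t$ and $L$.

**Lemma A.2.** *For each polynomial field $P$ and each $S$, there is a constant $C_P$ with the following property. If $X=BP_1+P_2$, where $B$ is bounded and $P_1,P_2$ are polynomial fields, then*
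$$\|X(t)P(t)\Omega\|\le C_P\|X(t)\Omega\|+o(1)$$
*uniformly for $|t|\le S\ell$.*

*Proof.* By induction on the number of factors, we may take $P$ to be an atom $Z$. Let $\mathsf J$ be the modular conjugation. Then $Z\Omega=\mathsf J\tilde Z\mathsf J\Omega$, where $\tilde Z=\Delta^{1/2}Z^*\Delta^{-1/2}$ is an atom, and $\mathsf J\tilde Z\mathsf J$ commutes with $X$.

Write $\{\tilde Z^*,\tilde Z\}=c+R$, with $c=\omega(\{\tilde Z^*,\tilde Z\})\le C$. Wick's rule assigns the value zero to $R^4$, so $\|R^2\Omega\|\to0$ by Lemma A.1. With $R'=\mathsf JR\mathsf J$,
$$\|XZ\Omega\|^2\le c\|X\Omega\|^2+\|X\Omega\|\,\|XR'\Omega\| .$$
The last factor tends to zero, because $B$ is bounded and $\|P_aR'\Omega\|^2\le\|P_a^*P_a\Omega\|\,\|R^2\Omega\|$ for $a=1,2$. $\Box$

*Approximation of the true fields.* Call a bounded field $X$ *$S$-regular* if, for every $S'<S$, both $X$ and $X^*$ are limits of polynomial fields in the seminorm
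$$\limsup_L\Big(\frac1\ell\int_{S'\ell}^{S\ell}\|X(t)\Omega\|^2dt\Big)^{1/2}.$$
Products of $S$-regular fields are $S$-regular. Indeed, by Lemma A.2,
$$\|(XY-P'P)\Omega\|\le\|X\|\,\|(Y-P)\Omega\|+C_P\|(X-P')\Omega\|+o(1), \tag{A.3}$$
and we choose $P$ first and then $P'$.

Regularity is also preserved by fixed shifts, by multiplication with $1_{t>0}$, and by uniform norm limits. By equicontinuity, the integrals in the series of section 3 can be approximated by finite sums. Thus, if all the $\psi$ are $S$-regular, so are all the $b$. Since $b$ is odd, its approximants may be taken odd.

We claim that, for every $S$, each $\psi$ and $\psi^*$ is a limit of atoms in the above seminorm. By (A.1), it suffices to approximate $f(D)\psi$. For the reservoirs, and for $S=0$, a free atom will do.

Assume the claim for $S$. Since $d\ge\frac12$, the kernel of $f(D)e^{\mathrm i\ell k(D)}$ has $L^1$-norm $o(1)$ outside an interval $[\ell/4,C\ell]$. So, on a window ending at $(S+\frac18)\ell$, we may multiply $b$ in (A.2) by a compactly supported cutoff $\chi(t/\ell)$ that vanishes for $t\ge S\ell$. By Plancherel's theorem, we may then replace $b$ by an odd polynomial approximant. The result is a returned atom. This proves the claim for $S+\frac18$, and hence for all $S$.

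*Identification of the limit.* By the claim, (A.3) and Lemma A.1, the moments of the fields $\psi^\#(s\ell+u)$ obey Wick's rule up to errors that tend to zero in measure in $s$. Since the moments are bounded, the errors tend to zero in $L^1_{loc}(ds)$. For the same reasons, the two-point functions are precompact in $L^1_{loc}(ds)$.

Pass to a subsequence along which they converge for all $u$. The limits are invariant under a common shift of the arguments $u$. By gauge invariance and the asymptotic anticommutation relations, the limiting moments at contact $i$ are those of a state $\omega_{n^i(s)}$, for some measurable $n^i$ with values in $[0,1]$.

The series for $\varphi$ and $b$ converge in norm, so their moments converge too. In particular, the limiting spectral density $w_b(\varepsilon,s)$ of $b$ is $\rho\,Tn^i(s)$ for $s>0$. For $s<0$, it is $\rho$ times the initial Fermi function of the segment.

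Multiplication by $e^{\mathrm ipt/\ell}$ shifts $D$ by $p/\ell$. Hence, in operator norm on $L^2(\mathbf R)$,
$$(fe^{\mathrm i\ell k})(D)^*\,e^{\mathrm ipt/\ell}\,(fe^{\mathrm i\ell k})(D)-e^{\mathrm ipt/\ell}\,(|f|^2e^{\mathrm ipd})(D)\to0 .$$
Write a test function $\chi(t/\ell)$ as a Fourier integral. Apply this identity to (A.2), after cutting $b$ off to a window of length $O(\ell)$. With $w_\psi=\rho n$ the limiting spectral density of $\psi$, we find
$$\iint\chi(s)\,|f|^2\,w_{\psi_r}\,d\varepsilon\,ds=\iint\chi(s+d(\varepsilon))\,|f|^2\,w_{b_l}\,d\varepsilon\,ds,$$
and the same with $l$ and $r$ exchanged. This is (4.1), together with its initial data. By uniqueness, the whole sequence converges, which proves the first assertion of the theorem.

The energy of a segment changes, through each of its ends, at the rate $2\operatorname{Im}\langle(D\varphi)^*F\rangle$. Here $D\varphi$ is approximated by symmetric difference quotients, uniformly in $L$. The limit of the rate is therefore $2\int\varepsilon\operatorname{Im}W_j=(2\pi)^{-1}\int\varepsilon Q_j\,d\varepsilon$. This gives the assertion about the current. Integrating in time gives the assertion about the energy. $\Box$

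**Proof of Theorem 4.2**

For $g\in C_c^\infty(I)$, put $b[g]=(g(D)b_1)(0)$. Its operator norm is $\|g\|$, so the definition extends to $L^2(\rho\,d\varepsilon)$.

**Lemma A.3.** *We have $\mathcal D(n)\ge0$ and $\int\varepsilon(Q_1+Q_2)d\varepsilon=0$. If $Y$ is an odd series in the outgoing fields and $p=(Tn)_1$, then*
$$\big|\omega_n\big(Y\,b[(1-p)g]-b[pg]\,Y\big)\big|\le C\|Y\|_{\mathcal W}\,\|g\|\,\mathcal D(n)^{1/2}. \tag{A.4}$$

*Proof.* We approximate the contact by a finite system. For each of the two chains, take modes $a_q$ with energies $\varepsilon_q=2\pi q/\tau\in I$. Put
$$\psi^\tau(t)=\sum_qw_qe^{-\mathrm i\varepsilon_qt}a_q,\qquad w_q^2=2\pi\rho(\varepsilon_q)/\tau .$$
The anticommutator of these fields is $K^\tau(t)=\sum_mK(t+m\tau)$.

Let $H^\tau$ be the free Hamiltonian plus the contact interaction built from $\psi^\tau(0)$. Put $b_q=e^{\mathrm i\tau H^\tau}a_qe^{-\mathrm i\tau H^\tau}$, and define $b^\tau(t)$ from the $b_q$ as $\psi^\tau$ is defined from the $a_q$. Let $\omega^\tau$ be the product state of the $a_q$ whose occupation numbers are the bin averages of $n$, moved by $O(1/\tau)$ towards $\frac12$ so that $\omega^\tau$ is faithful.

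Duhamel's formula gives (3.1), with $K^\tau$ in place of $K$ and time integrals restricted to $[0,\tau]$. At distance $t_0$ from $0$ and $\tau$, these changes produce errors in norm that vanish as $t_0\to\infty$. So, after averaging over $t\in[0,\tau]$, the moments of $b^\tau(t+\cdot)$ in $\omega^\tau$ converge to those of $b$ in $\omega_n$. In particular,
$$\frac{2\pi}\tau\sum_q\chi(\varepsilon_q)\,\omega^\tau(b_q^*b_q)\to\int\chi\,Tn\,d\varepsilon$$
for continuous $\chi$. The free energy-content $\sum\varepsilon_qa_q^*a_q$ changes by at most twice the norm of the interaction. This proves energy conservation.

Let $\tilde p$ be a smooth pair with values in a compact subset of $(0,1)$. Let $\sigma$ be the product state of the $b_q$ with occupation numbers $\tilde p(\varepsilon_q)$. By concavity of $\eta$,
$$\limsup_\tau\frac{2\pi}\tau S(\omega^\tau|\sigma)\le\mathcal D(n)+S(Tn|\tilde p). \tag{A.5}$$
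We can make $S(Tn|\tilde p)$ and $\|\tilde p-Tn\|$ arbitrarily small. Hence $\mathcal D(n)\ge0$.

Now let $Y$ be an odd monomial of degree $m$, let $Y(t)$ be its translate built from $b^\tau$, and let $g$ be smooth. Put
$$X=\int_0^\tau\big(Y(t)\,b^\tau[(1-\tilde p_1)g](t)-b^\tau[\tilde p_1g](t)\,Y(t)\big)\,dt .$$
Then $X=X(y)$ in the notation of section 2, where
$$y_q=w_q\,g(\varepsilon_q)\int_0^\tau e^{-\mathrm i\varepsilon_qt}\,Y(t)\,dt$$
for the modes of the first chain, and $y_q=0$ for the second.

For large $\tau$, the anticommutation relations give $\int_0^\tau\|\{Y(t),Y(t')^*\}\|\,dt'\le Cm^2$. Hence
$$\|y_q\|^2\le\|\{y_q,y_q^*\}\|\le Cm^2\,\tau\,w_q^2\,|g(\varepsilon_q)|^2,$$
and so $N(y)\le Cm\sqrt\tau\,\|g\|$.

In $[b_q^\#,X]$, the contraction with the factor $b^\tau[\cdot]$ gives a bounded multiple of $y_q$. The contraction with one of the $m$ factors of $Y$ gives $w_q\int_0^\tau e^{\pm\mathrm i\varepsilon_qt}R(t)\,dt$, up to a phase, where $R(t)$ is independent of $q$ and $\|R(t)\|\le C\|g\|$. By Bessel's inequality,
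$$N([b^\#,X])\le Cm\sqrt\tau\,\|g\| .$$

Apply Theorem 2.1, divide by $\tau$, and use (A.5). Let $\tau\to\infty$ and then $\tilde p\to Tn$. This gives (A.4) for monomials, with constant $Cm$. The general case follows by summation and by continuity in $g$. $\Box$

*Proof of (i).* Take $Y=\psi_1(0)^*$. It is a series in $b$ of bounded norm. By Wick's theorem,
$$\omega_n(YF_1(t))=\int\rho\,n_1\Sigma\,e^{-\mathrm i\varepsilon t}d\varepsilon,$$
and $\omega_n(F_1(t)Y)$ is the same with $1-n_1$ in place of $n_1$. Here $|\Sigma|\le C|\lambda|$, by (3.2).

The expectation in (A.4) is therefore $-\int\rho\,g\,(1-2\pi\mathrm i\rho\Sigma)\,Q_1\,d\varepsilon$. Hence $\|Q_1\|^2\le C\mathcal D(n)$, and likewise for $Q_2$. For $n=(f_\beta,f_\beta)$, energy conservation gives $S(Tn|n)=-\mathcal D(n)\le0$. So $Tn=n$.

*Approximate detailed balance.* Next take
$$Y=\psi_1(t_3)^*\big(\psi_2(t_4)^*\psi_2(t_2)-\omega_n(\psi_2(t_4)^*\psi_2(t_2))\big).$$
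It has zero correlation with $\psi_1$. In $\omega_n(YF_1(t))$ and $\omega_n(F_1(t)Y)$, each of its three factors must be contracted with a factor of $F_1$.

Sum over these choices, and take the expectation of the remaining factors. In both orderings this produces the same kernel $\gamma_n(\varepsilon_2,\varepsilon_3,\varepsilon_4)$. It is the Fourier transform of a measure dominated by a fixed finite measure, so the $\gamma_n$ are equicontinuous. By (3.2), up to an overall sign, $|\gamma_n-\lambda|\le C\lambda^2\le|\lambda|/2$.

For $\varepsilon+\varepsilon_2=\varepsilon_3+\varepsilon_4$, define
$$B_n=(1-n_1(\varepsilon))(1-n_2(\varepsilon_2))\,n_1(\varepsilon_3)\,n_2(\varepsilon_4)-n_1(\varepsilon)\,n_2(\varepsilon_2)\,(1-n_1(\varepsilon_3))(1-n_2(\varepsilon_4)).$$
Use (i) to replace $p$ by $n_1$ in (A.4). For every exponential $\Xi=e^{\mathrm i(t_3\varepsilon_3+t_4\varepsilon_4-t_2\varepsilon_2)}$, we obtain
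$$\Big\|\iint\Xi\,\rho(\varepsilon_2)\rho(\varepsilon_3)\rho(\varepsilon_4)\,\gamma_n\,B_n\,d\varepsilon_2\,d\varepsilon_4\Big\|\le C\,\mathcal D(n)^{1/2}. \tag{A.6}$$
The norm is taken in the variable $\varepsilon$. The same bound holds with the two chains exchanged.

*Proof of (ii).* Let $n^k$ be symmetric, with $\mathcal D(n^k)\to0$. Passing to a subsequence, we may assume that $n^k\to n$ weakly and that $\gamma_{n^k}$ converges uniformly. Trigonometric polynomials are dense in $L^1(I^3)$. So (A.6) implies
$$\iint\Xi\,B_{n^k}\,d\varepsilon_2\,d\varepsilon_4\to0\quad\text{in }L^2(I) \tag{A.7}$$
for every bounded $\Xi(\varepsilon_2,\varepsilon_3,\varepsilon_4)$ with compact support in $I^3$.

We first show that $n^k$ converges strongly. Let $U=[-a,a]$, and take
$$\Xi=(2a)^{-2}\,1_U(\varepsilon_2)\,1_U(\varepsilon_4)\,1_{|\varepsilon_3|\le2-a}.$$
Put
$$R^k(u)=(2a)^{-2}\int(1_Un_2^k)(x+u)\,\big(1_U(1-n^k_2)\big)(x)\,dx,\qquad P^k(u)=R^k(u)-R^k(-u).$$
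Then $0\le R^k\le1/(2a)$, $R^k$ is supported in $[-2a,2a]$, and $\int R^k=\frac14$ because $n_2^k$ is symmetric. For $|\varepsilon|\le2-3a$, the left side of (A.7) equals
$$R^k*n_1^k-n_1^k\,\big(\tfrac14+P^k*n_1^k\big).$$

The function $P^k$ is linear in $n_2^k$, so it converges in $L^1$ to some $P_a$. This limit has integral zero, $L^1$-norm at most $\frac12$, and support in $[-2a,2a]$. Extend $n_1^k$ and $n_1$ by zero. Then $P^k*n_1^k\to P_a*n_1$, and the latter tends to zero in $L^2$ as $a\to0$. Hence
$$\lim_{a\to0}\limsup_k\|R^k*n_1^k-\tfrac14n_1^k\|_{L^2(\mathbf R)}=0 .$$
The bounds on $R^k$ give $\int R^k(u)(1-\cos ut)\,du\ge c>0$ for $|t|\ge1/a$, with $c$ independent of $a$ and $k$. So the Fourier transforms of the $n_1^k$ have uniformly small $L^2$ tails. Thus $n_1^k\to n_1$ strongly, and likewise $n_2^k\to n_2$. By (A.7), $B_n=0$ almost everywhere.

It remains to solve $B_n=0$. Put $R_j(u)=\int n_j(\varepsilon+u)(1-n_j(\varepsilon))\,d\varepsilon$, the integral being over $\varepsilon,\varepsilon+u\in I$. These functions are continuous.

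Suppose first that $R_1(0)>0$. Integrating $B_n=0$ over the variable of the first chain gives
$$R_1(-u)\,n_2(x+u)(1-n_2(x))=R_1(u)\,n_2(x)(1-n_2(x+u)),$$
and $R_1(\pm u)>0$ for small $u$. So the sets $\{n_2=0\}$ and $\{n_2=1\}$ are invariant under small translations. By symmetry they are null. The increments of $\log((1-n_2)/n_2)$ depend only on $u$, and do so continuously. This function is therefore affine, and by symmetry $n_2=f_\beta$. Then $R_2(0)>0$, and the same argument shows that $n_1$ is a Fermi function. The equation $B_n=0$ forces the two temperatures to agree. The case $R_2(0)>0$ is identical.

Otherwise $n_1$ and $n_2$ take only the values $0$ and $1$. The two terms of $B_n$ cannot both equal $1$, so both vanish. Hence $R_1(-u)R_2(u)=0$ for all $u$.

The set of $u\in(0,4)$ with $R_j(u)=0$ is relatively closed and is stable under addition. If it accumulates at $0$, it is all of $(0,4)$, and $n_j$ is nonincreasing. Likewise, if $R_j(-u)=0$ for arbitrarily small $u>0$, then $n_j$ is nondecreasing. Consider both signs of $u$, and note that neither $n_j$ is constant. We find that $n_1$ and $n_2$ are both nonincreasing or both nondecreasing. By symmetry, $n_1=n_2=f_{\pm\infty}$. This proves (ii).

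*Proof of (iii).* Suppose that $\mu(n^k)\in\mathcal K$ and $\mathcal D(n^k)/\alpha_k^2\to0$, where $\alpha_k=\|\delta(n^k)\|$. By (ii), $\alpha_k\to0$. Put $f^k=f^{\mu(n^k)}$ and
$$g^k=\frac{\delta(n^k)}{\alpha_k\,f^k(1-f^k)} .$$
We may assume that $f^k\to f_\beta$ with $\beta$ finite, that $g^k\to g$ weakly, and that $\gamma_{n^k}$ converges uniformly.

Since $B$ vanishes at equilibrium,
$$B_{n^k}=\alpha_k\,\Pi^k\,\big[g^k_1(\varepsilon_3)+g^k_2(\varepsilon_4)-g^k_1(\varepsilon)-g^k_2(\varepsilon_2)\big]+\text{remainder}.$$
Here $\Pi^k\ge c>0$ is the common equilibrium value of the two terms of $B$. The remainder is bounded by a sum of products of $|\delta(n^k)|$ at two different arguments. For fixed $\varepsilon$, any two of $\varepsilon_2,\varepsilon_3,\varepsilon_4$ are independent variables. So the remainder contributes $O(\alpha_k^2)$ to (A.6).

Take $\Xi=1$ in (A.6) and divide by $\alpha_k$. The coefficient of $g_1^k(\varepsilon)$ is bounded away from zero, because $\operatorname{Re}(\gamma_n/\lambda)\ge\frac12$. The other three terms are given by convergent sequences of Hilbert–Schmidt operators. Hence $g_1^k$ converges strongly, and so does $g_2^k$. In particular $g\ne0$.

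Taking all exponentials $\Xi$ in (A.6) now gives
$$g_1(\varepsilon)+g_2(\varepsilon_2)=g_1(\varepsilon_3)+g_2(\varepsilon_4)$$
almost everywhere. So $g_1$ and $g_2$ are affine, with a common slope. They are odd, so $g_1=g_2=c\,\varepsilon$. But $\int\rho\,\varepsilon\,(\delta_1+\delta_2)\,d\varepsilon=0$ by the definition of $\mu(n)$. This forces $c=0$, a contradiction. $\Box$
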